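\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[lemma]{Remarks}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\mathcal X}
\newcommand{\Xt}{\widetilde{\mathcal X}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\DM}{\mathrm{DM}^{\mathrm{eff}}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
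\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[Reduced norms and $K$-theory over number fields]{Reduced norms and the $K$-theory of central simple algebras over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the reduced norm on $K_2$ is injective for every central simple algebra over a number field, as was expected by A.~Merkurjev and A.~Suslin. We also show that the higher $K$-groups of such an algebra depend only on its center and on the real places at which it ramifies. As an application, we compute $K_2$ of maximal orders.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a central simple algebra over a number field $k$ and let $S(A)$ be the set of real places of $k$ at which $A$ ramifies. By the theorems of Hasse--Schilling and S.~Wang \cite{Wa}, the reduced norm identifies $K_1(A)$ with the group of elements of $k^*$ which are positive at the places of $S(A)$. In \cite{MS}, \S17, A.~Merkurjev and A.~Suslin obtained the analogous statement for $K_2$ when the index of $A$ is square-free (for earlier work on $K_2(A)$, see \cite{RS}). A reduced norm $\Nrd\colon K_2(A)\ra K_2(k)$ exists for any index \cite{Su2}, and the assertion that the restriction on the index is superfluous is known as the Merkurjev--Suslin conjecture.

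The main difficulty is injectivity; for the image, see \cite{BR} and \cite{Su1}. B.~Kahn and M.~Levine \cite{KL} proved injectivity over any field, again for square-free index. Their hypothesis cannot be dropped over arbitrary fields, because $SK_1$ need not vanish. In this paper we remove it over number fields. For $q\geq 1$, let
$$
\sgn_A\colon K_q^M(k)\lra\bigoplus_{v\in S(A)}K_q^M(k_v)/2=(\Z/2)^{S(A)}
$$
be the natural map.

\begin{theorem}\label{main1}
Let $A$ be a central simple algebra over a number field $k$. Then the sequence
$$
0\lra K_2(A)\overset{\Nrd}\lra K_2(k)\overset{\sgn_A}\lra(\Z/2)^{S(A)}\lra 0
$$
is exact.
\end{theorem}

Thus $K_1(A)$ and $K_2(A)$ do not depend on the invariants of $A$ at the finite places. In higher degrees there is no natural reduced norm \cite{Me}. Nevertheless, A.~Suslin and A.~Yufryakov \cite{SY} and L.~Hesselholt, M.~Larsen and A.~Lindenstrauss \cite{HLL} showed that a division algebra over a nonarchimedean local field has the same completed higher $K$-groups as its center. The following global counterpart includes the $2$-primary torsion in the presence of real places.

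\begin{theorem}\label{main2}
Let $A$ and $A'$ be central simple algebras over a number field $k$ such that $S(A)=S(A')$. Then, for every prime $\ell$, the $\ell$-completions of the spectra $\tau_{\geq1}K(A)$ and $\tau_{\geq1}K(A')$ are equivalent. Further, $K_n(A)\simeq K_n(A')$ for every $n\geq1$.
\end{theorem}

In particular, $A$ has the same higher $K$-groups as a quaternion algebra over $k$, and as $k$ itself if $S(A)$ is empty.

Both theorems rest on a vanishing result for motives (Proposition \ref{vanish}). We deduce it from the prime degree case treated in \cite{KL} by splitting one symbol at a time. An induction of this kind underlies Suslin's theorem on the surjectivity of reduced norms in cohomological dimension $2$ \cite{Su1}; see \cite{ILA} for its extension to Milnor $K$-theory. Our use of \v Cech simplicial schemes follows V.~Voevodsky \cite{Vo}.

The paper is organized as follows. Section 2 collects the facts from Galois and motivic cohomology that we need. Section 3 contains the vanishing result, and Theorems \ref{main1} and \ref{main2} are proved in Section 4. In Section 5 we apply them to maximal orders, Schur multipliers and group algebras.

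\section{Preliminaries}

We fix a number field $k$. The letters $F$ and $E$ denote finitely generated extensions of $k$, and we set
$$
w(F)=1+\operatorname{trdeg}(F/k).
$$
Thus $F(\sqrt{-1})$ has cohomological dimension at most $w(F)+1$.

\begin{definition}
A class in $\Br F$, or a central simple $F$-algebra, is called {\it indefinite} if it is split by every real closure of $F$.
\end{definition}

The indefinite classes form a subgroup of $\Br F$, and they remain indefinite over any extension of $F$. By class field theory, the group of indefinite classes over $k$ is the kernel of the sum map $\bigoplus_{v\nmid\infty}\Q/\Z\ra\Q/\Z$. It is therefore divisible.

\begin{lemma}\label{real}
Let $\ell$ be a prime.
\begin{enumerate}
\item[(i)] If $m\geq w(F)+2$, a class in $H^m(F,\mu_\ell^{\otimes j})$ which vanishes over every real closure of $F$ is zero.
\item[(ii)] If $\mu_\ell\subset F$, every indefinite class $\alpha\in\Br F$ with $\ell\alpha=0$ is a sum of classes of indefinite algebras of degree $\ell$.
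\end{enumerate}
\end{lemma}

\begin{proof}
If $\ell$ is odd or $F$ has no ordering, then the group in (i) is zero and (ii) is the main theorem of \cite{MS}. So let $\ell=2$ and let $F$ be formally real. By \cite{Ar}, a class in $H^*(F,\Z/2)$ which vanishes over every real closure is killed by a power of $(-1)\in H^1(F,\Z/2)$. Since $H^m(F(\sqrt{-1}),\Z/2)=0$ for $m\geq w(F)+2$, cup product with $(-1)$ is injective in these degrees. This proves (i).

For (ii), choose $r\geq 1$ with $(-1)^r\cup\alpha=0$. The annihilator of a nonzero symbol in $K_*^M(F)/2=H^*(F,\Z/2)$ is generated by elements of degree one \cite{OVV}, Theorem 3.3. Hence $\alpha=\sum_j(a_j)\cup(s_j)$ with $(-1)^r\cup(s_j)=0$. Each $s_j$ is then positive in every ordering, so the quaternion algebras $(a_j,s_j)$ are indefinite.
\end{proof}

Let $\DM(F)$ be the unbounded triangulated category of effective motives over $F$, and write $H^i(F,N)=\Hom(\Z,N[i])$. We use the following standard properties \cite{MVW,CD}.

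The category $\DM(F)$ is compactly generated by the motives $M(W)$ of smooth projective varieties. The base change functors $N\mapsto N_E$ are monoidal, and $H^i(E,N_E)$ is the colimit of the groups $\Hom(M(U),N[i])$ over the smooth models $U$ of $E/F$. The heart of the homotopy $t$-structure $(D^{\leq t},D^{\geq t})$ consists of the homotopy invariant Nisnevich sheaves with transfers. Such a sheaf is zero if it vanishes on all fields. The tensor product is right $t$-exact, $M(U)\in D^{\leq0}$ for $U$ smooth, and $\Z(n)\in D^{\leq n}$. Consequently
\begin{equation}\label{conn}
H^i(F,N(n))=0\qquad\text{if $N\in D^{\leq t}$ and $i>t+n$}.
\end{equation}
We call $N$ {\it bounded above} if $N\in D^{\leq t}$ for some $t$.

For a nonempty smooth projective $F$-variety $Y$, let $\X_Y$ be the motive of the simplicial scheme $r\mapsto Y^{r+1}$ and let $\Xt_Y$ be the cone of $\X_Y\ra\Z$. See \cite{Vo}, Appendix B. Then $(\Xt_Y)_E=0$ if $Y(E)\neq\emptyset$, and
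\begin{equation}\label{cech}
M(Y)\otimes\Xt_Y=0,\qquad \X_Y\otimes\X_Y\simeq\X_Y.
\end{equation}
The skeletal filtration shows that $\X_Y$ lies in the localizing subcategory generated by the $M(Y^r)$, $r\geq1$, and that the cone of $M(Y)\ra\X_Y$ lies in $D^{\leq-1}$.

Now let $B$ be a central simple $F$-algebra. Following \cite{KL}, let $\Z_B\subset\Z$ be the homotopy invariant subsheaf with transfers given on a connected smooth $F$-scheme $U$ by $\Z_B(U)=\ind(B_{F(U)})\,\Z$. Its formation commutes with extension of the base field. Set $\Z_B(q)=\Z_B\otimes\Z(q)$.

\begin{theorem}[Kahn--Levine]\label{kl}
Let $B$ be a central simple $F$-algebra with Severi--Brauer variety $Y$.
\begin{enumerate}
\item[(i)] There exists a convergent spectral sequence
$$
E_2^{p,q}=H^{p-q}(F,\Z_B(-q))\Longrightarrow K_{-p-q}(B),\qquad q\leq0.
$$
It is compatible with extension of the base field, and it is the usual motivic spectral sequence when $B$ is split.
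\item[(ii)] Assume that $B$ has prime degree $\ell$. Then the natural map $H^p(F,\Z_B(q))\ra H^p(F,\Z(q))$ is bijective for $p<q$, and the sequence
\begin{multline*}
0\ra H^q(F,\Z_B(q))\ra K_q^M(F)\overset{\cup[B]}\lra H^{q+2}(F,\mu_\ell^{\otimes q+1})\\
\ra H^{q+2}(F(Y),\mu_\ell^{\otimes q+1})
\end{multline*}
is exact.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite{KL}, Introduction and \S6. Part (ii) is deduced there from the Beilinson--Lichtenbaum conjecture, which is now a theorem \cite{Vo2}.
\end{proof}

\section{Negligible motives}

\begin{definition}
A motive $N\in\DM(F)$ is called {\it negligible} if $H^i(F,N(n))=0$ for all $i\in\Z$ and all $n\geq w(F)$.
\end{definition}

The negligible motives form a localizing subcategory of $\DM(F)$.

\begin{lemma}\label{coniveau}
Let $N\in\DM(F)$ and let $W$ be a smooth projective $F$-variety. If $N_{F(x)}$ is negligible for every point $x\in W$, then $N\otimes M(W)$ is negligible.
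\end{lemma}

\begin{proof}
We may assume that $W$ has pure dimension $d$. Let $n\geq w(F)$. By duality and cancellation,
$$
H^i(F,N\otimes M(W)(n))=\Hom(M(W),N(n+d)[i+2d]).
$$
The groups on the right are the abutment of the coniveau spectral sequence. By the Gysin triangles and cancellation, a point $x$ of codimension $c$ contributes the groups $H^*(F(x),N_{F(x)}(n+d-c))$ to its $E_1$-term. These vanish, since $n+d-c\geq w(F)+d-c=w(F(x))$.
\end{proof}

\begin{lemma}\label{prime}
Let $B$ be an indefinite $F$-algebra of prime degree $\ell$. Then $N\otimes(\Z/\Z_B)$ is negligible for every $N\in\DM(F)$.
\end{lemma}

\begin{proof}
First let $N=\Z$ and let $q\geq w(F)$. By Theorem \ref{kl}(ii) and \eqref{conn}, the group $H^i(F,(\Z/\Z_B)(q))$ is zero for $i\neq q$. For $i=q$, it is the group of classes in $H^{q+2}(F,\mu_\ell^{\otimes q+1})$ which vanish over $F(Y)$. Over a real closure $R$ of $F$, the variety $Y$ becomes a projective space, so $R(Y)/R$ is purely transcendental. Such a class therefore vanishes over every $R$, and it is zero by Lemma \ref{real}(i). Thus $\Z/\Z_B$ is negligible.

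The same holds over every extension $E$ of $F$. Lemma \ref{coniveau} now gives the assertion for $N=M(W)$ with $W$ smooth and projective. Since these motives generate $\DM(F)$, the general case follows.
\end{proof}

\begin{lemma}\label{descent}
Let $B$ be an indefinite $F$-algebra of prime degree and let $N\in\DM(F)$ be bounded above. If $N_E$ is negligible for every extension $E/F$ which splits $B$, then $N$ is negligible.
\end{lemma}

\begin{proof}
Let $Y$ be the Severi--Brauer variety of $B$. For $r\geq1$, all residue fields of $Y^r$ split $B$, so $N\otimes M(Y^r)$ is negligible by Lemma \ref{coniveau}. Hence $N\otimes\X_Y$ is negligible, and it remains to treat $N\otimes\Xt_Y$.

Set $N_j=N\otimes\Xt_Y\otimes\Z_B^{\otimes j}$ for $j\geq0$, and choose $t$ with $N_0\in D^{\leq t}$. The cone of $N_{j+1}\ra N_j$ is $N_j\otimes(\Z/\Z_B)$. Thus, by Lemma \ref{prime},
\begin{equation}\label{const}
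H^i(F,N_0(n))\simeq H^i(F,N_j(n))\qquad\text{for all $j\geq0$ and $n\geq w(F)$}.
\end{equation}
On the other hand, the section $1\in\Z_B(Y)$ defines a morphism $M(Y)\ra\Z_B$. It is surjective on cohomology sheaves of degree $0$, because the degrees of the closed points of $Y_E$ generate $\ind(B_E)\Z$ for every $E$. Its cone $C$ therefore lies in $D^{\leq-1}$. Since $N_j\otimes M(Y)=0$ by \eqref{cech}, we have $N_{j+1}\simeq N_j\otimes C$, whence $N_j\in D^{\leq t-j}$. By \eqref{conn}, the right-hand side of \eqref{const} is zero for large $j$.
\end{proof}

\begin{proposition}\label{vanish}
Let $\alpha\in\Br F$ be indefinite and let $N\in\DM(F)$ be bounded above. If $N_E=0$ for every extension $E/F$ which splits $\alpha$, then $N$ is negligible.
\end{proposition}

\begin{proof}
It suffices to treat $N\otimes\Z_{(\ell)}$ for each prime $\ell$, so we assume that $N$ is $\ell$-local. A field $E$ which splits the $\ell$-primary component of $\alpha$ has a finite extension of degree prime to $\ell$ which splits $\alpha$. By restriction and transfer, $N_E=0$. We may therefore assume that $\ell^m\alpha=0$ for some $m\geq0$.

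We argue by induction on $m$, for all fields $F$ simultaneously. If $m=0$, then $N=0$. Let $m\geq1$. Using restriction and transfer again, we may assume that $\mu_\ell\subset F$. By Lemma \ref{real}(ii),
$$
\ell^{m-1}\alpha=[B_1]+\dots+[B_s],
$$
where the $B_j$ are indefinite of degree $\ell$. If $E$ splits $B_1,\dots,B_s$, then $\ell^{m-1}\alpha_E=0$, and $N_E$ is negligible by the induction hypothesis. Now suppose, for some $j\geq 1$, that $N_E$ is negligible whenever $E$ splits $B_1,\dots,B_j$. By Lemma \ref{descent}, applied to $B_j$ over a field which splits $B_1,\dots,B_{j-1}$, the same holds with $j-1$ in place of $j$. The case $j=0$ is the assertion.
\end{proof}

\section{The main theorems}

We first extend Theorem \ref{kl}(ii) to algebras of arbitrary index over $k$.

\begin{proposition}\label{motivic}
Let $A$ be a central simple $k$-algebra and let $q\geq1$. Then $H^p(k,\Z_A(q))\ra H^p(k,\Z(q))$ is bijective for $p<q$, and the sequence
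$$
0\lra H^q(k,\Z_A(q))\lra K_q^M(k)\overset{\sgn_A}\lra(\Z/2)^{S(A)}\lra0
$$
is exact.
\end{proposition}

\begin{proof}
Choose $a\in k^*$ which is negative exactly at the places of $S(A)$, and let $Q$ be the quaternion algebra $(-1,a)$. Then $\alpha=[A]-[Q]$ is indefinite. Put $\mathcal F=\Z_A\cap\Z_Q\subset\Z$. The algebras $A$ and $Q$ have the same index over any field which splits $\alpha$, so $\Z_A/\mathcal F$ and $\Z_Q/\mathcal F$ vanish over such a field. By Proposition \ref{vanish}, both sheaves are negligible. As $w(k)=1$, we obtain isomorphisms
$$
H^p(k,\Z_A(q))\overset{\sim}\longleftarrow H^p(k,\mathcal F(q))\overset{\sim}\lra H^p(k,\Z_Q(q))
$$
which are compatible with the maps to $H^p(k,\Z(q))$.

We may thus replace $A$ by $Q$ and apply Theorem \ref{kl}(ii). By Lemma \ref{real}(i), an element $x\in K_q^M(k)$ satisfies $x\cup[Q]=0$ exactly when it does so at every real place, that is, when $\sgn_A(x)=0$. Finally, the symbols $\{b,-1,\dots,-1\}$ with $b\in k^*$ show that $\sgn_A$ is surjective.
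\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The terms of the spectral sequence of Theorem \ref{kl}(i) which contribute to $K_2(A)$ are the groups $H^{2q-2}(k,\Z_A(q))$ with $q\geq0$. For $q=0$ this group is zero because $\Z_A$ is a sheaf, and for $q\geq3$ it is zero by \eqref{conn}. For $q=1$, Proposition \ref{motivic} identifies it with $H^0(k,\Z(1))=0$. Hence the edge map
$$
e\colon H^2(k,\Z_A(2))\lra K_2(A)
$$
is surjective.

Let $F$ be the function field of the Severi--Brauer variety of $A$. By \cite{Su2}, the map $K_2(k)\ra K_2(F)$ is injective, and its composite with $\Nrd$ is the restriction $K_2(A)\ra K_2(A_F)\simeq K_2(F)$. Comparing the spectral sequences over $k$ and over $F$, we see that $\Nrd\circ\, e$ is, up to sign, the map induced by $\Z_A\subset\Z$. By Proposition \ref{motivic}, this map is injective and its image is the kernel of the surjection $\sgn_A$. Thus $e$ is bijective and the theorem follows.
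\end{proof}

Proposition \ref{motivic} shows that two algebras with the same real ramification have the same $E_2$-terms in positive weights. It does not compare the differentials or the extensions, since no map between their $K$-theories is given. We now construct one after completion.

Let $\ell$ be a prime and let $P_0$ be a $\Gm$-gerbe over $k$ whose class $\beta_0\in\Br k$ is indefinite. By divisibility, there exist indefinite classes $\beta_m$, $m\geq1$, such that $\ell\beta_{m+1}=\beta_m$ for all $m\geq 0$. Choose $\Gm$-gerbes $P_m$ of class $\beta_m$ and morphisms $P_{m+1}\ra P_m$ which induce the $\ell$-th power map on $\Gm$. We regard the $P_m$ as presheaves of groupoids on smooth $k$-schemes, and hence as motivic spaces. Let $C_m\in D^{\leq0}$ be the tensor product of $\Z/\ell$ with the cone of $M(P_m)\ra\Z$.

\begin{lemma}\label{prozero}
Let $N\in\DM(k)$ lie in $D^{\leq0}$, let $q\geq1$ and let $i\in\Z$. If $r\geq1$ and $r>q-i$, then the transition map
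$$
H^i(k,N\otimes C_{m+r}(q))\lra H^i(k,N\otimes C_m(q))
$$
is zero for every $m\geq 0$.
\end{lemma}

\begin{proof}
Let $Y$ be a Severi--Brauer variety of class $\beta_{m+r}$. An object of $P_{m+r}(Y)$ gives equivalences $P_j\times Y\simeq B\Gm\times Y$ for $j\leq m+r$, under which the transition maps become the $\ell$-th power map of $B\Gm$. This map acts on $M(B\Gm)=\bigoplus_{s\geq0}\Z(s)[2s]$ by $\ell^s$ on the summand of index $s$. Consequently, for $j<m+r$, the map $C_{j+1}\ra C_j$ becomes zero after tensoring with $M(Y)$. It therefore factors through the natural map $C_{j+1}\ra C_{j+1}\otimes J$, where $J$ is the cone of $M(Y)\ra\Z$. It follows that $C_{m+r}\ra C_m$ factors through $C_{m+r}\otimes J^{\otimes r}$.

Set $N'=N\otimes C_{m+r}\otimes J^{\otimes r}$. It suffices to show that $H^i(k,N'(q))=0$. By Proposition \ref{vanish}, applied to $\beta_{m+r}$, the motive $N'\otimes\Xt_Y$ is negligible. Hence
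$$
H^i(k,N'(q))=H^i(k,N'\otimes\X_Y(q)).
$$
By \eqref{cech}, $J\otimes\X_Y$ is the cone of $M(Y)\ra\X_Y$, which lies in $D^{\leq-1}$. Thus $J^{\otimes r}\otimes\X_Y\simeq(J\otimes\X_Y)^{\otimes r}$ lies in $D^{\leq-r}$, and \eqref{conn} completes the proof.
\end{proof}

Let $\SH(k)$ be the stable motivic homotopy $\infty$-category, with effective covers $f_q$ and slices $s_q$. For $\mathcal E\in\SH(k)$, let $\Gamma(\mathcal E)$ be the spectrum of maps from the unit object to $\mathcal E$. The $K$-theory of $\cO_U\otimes A$-modules on smooth $k$-schemes $U$ is represented by a Bott periodic spectrum $\KGL^A$, and $s_q\KGL^A$ is the Eilenberg--MacLane spectrum of $\Z_A(q)[2q]$. See \cite{KL}, \S6, and \cite{ENY}. Put $\mathcal E^A=f_1\KGL^A$. Since $\Gamma(s_0\KGL^A)$ is the discrete spectrum $K_0(A)$, we have
\begin{equation}\label{cover}
\Gamma(\mathcal E^A)\simeq\tau_{\geq1}K(A).
\end{equation}

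\begin{proposition}\label{limit}
For every central simple $k$-algebra $A$, the projection
$$
\holim_m\ \Gamma(\mathcal E^A\wedge P_{m+})\lra\Gamma(\mathcal E^A)
$$
is an equivalence after $\ell$-completion.
\end{proposition}

\begin{proof}
Let $\mathcal C_m\in\SH(k)$ be the cofiber of $P_{m+}\ra S^0$, reduced modulo $\ell$. It is connective for the homotopy $t$-structure, and its motive is $C_m$. It suffices to show that the tower $\{\pi_j\Gamma(\mathcal E^A\wedge\mathcal C_m)\}_m$ is pro-zero for each $j$.

The spectrum $f_0\KGL^A$ is effective, and its homotopy sheaves of weight $0$ are the $K$-theory sheaves, which vanish in negative degrees. It is therefore connective \cite{Ba}, \S3. By periodicity, $f_q\KGL^A$ is $q$-connective, and so is $\Gamma(f_q\KGL^A\wedge\mathcal C_m)$. Hence $\pi_j\Gamma(\mathcal E^A\wedge\mathcal C_m)$ has a finite filtration, natural in $m$, whose graded pieces are subquotients of the groups
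$$
\pi_j\Gamma(s_q\KGL^A\wedge\mathcal C_m)=H^{2q-j}(k,\Z_A\otimes C_m(q)),\qquad1\leq q\leq j
$$
(for the equality, see \cite{RO}). Each of these towers is pro-zero by Lemma \ref{prozero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $P_0$ be the $\Gm$-gerbe of Morita equivalences between $A$ and $A'$. Its class is $\pm([A]-[A'])$, which is indefinite by hypothesis. Choose the $P_m$ as above.

Write $\SH(P_0)$ for the limit of the categories $\SH(U)$ over the smooth $k$-schemes $U$ equipped with a map to $P_0$, and let $\pi^*\colon\SH(k)\ra\SH(P_0)$ be the pullback functor. The tautological Morita equivalence over $P_0$ gives $\pi^*\KGL^A\simeq\pi^*\KGL^{A'}$. Since $f_1$ commutes with pullback along smooth morphisms, we obtain $\pi^*\mathcal E^A\simeq\pi^*\mathcal E^{A'}$. We pull this equivalence back to $P_m$ and apply the projection formula for the left adjoint of the pullback functor. This yields equivalences
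$$
\mathcal E^A\wedge P_{m+}\simeq\mathcal E^{A'}\wedge P_{m+}
$$
which are compatible as $m$ varies. The first assertion now follows from Proposition \ref{limit} and \eqref{cover}.

For $n=1$, the second assertion follows from the theorems of Hasse--Schilling and Wang. Let $n\geq2$ and let $\cM$ be a maximal order of $A$. The groups $K_n(\cM)$ are finitely generated \cite{Ku}, Chapter 7. Thus the localization sequence and Quillen's computation of the $K$-theory of finite fields show that $K_n(A)$ is finitely generated for odd $n$. For even $n$, they show that $K_n(A)$ is an extension of a subgroup of a direct sum of finite groups by a finitely generated group. In neither case does it contain $\Q_\ell/\Z_\ell$. Therefore the exact sequence
$$
0\ra\Ext(\Q_\ell/\Z_\ell,K_n(A))\ra\pi_n\big(K(A)^\wedge_\ell\big)\ra\Hom(\Q_\ell/\Z_\ell,K_{n-1}(A))\ra0,
$$
whose last term is torsion-free, identifies the $\ell$-primary torsion of $K_n(A)$ with that of the middle term. By the first assertion, $K_n(A)$ and $K_n(A')$ have isomorphic torsion subgroups.

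Finally, both groups become isomorphic to $K_n(k)\otimes\Q$ after tensoring with $\Q$, by transfer from a finite Galois splitting field. For even $n$ they are torsion, by Borel's theorem. For odd $n$ they are finitely generated of the same rank. This completes the proof.
\end{proof}

\begin{remarks}\indent
\begin{enumerate}
\item[(a)] The equivalence in Theorem \ref{main2} is constructed from a choice of the gerbes $P_m$. We do not claim that it is canonical.
\item[(b)] We have not treated global function fields. In characteristic $p$, our argument would need an analogue of Theorem \ref{kl}(ii) for algebras of degree $p$.
\end{enumerate}
\end{remarks}

\section{Applications}

Let $\cO$ be the ring of integers of $k$.

\begin{corollary}\label{orders}
Let $\cM$ be a maximal $\cO$-order in a central simple $k$-algebra $A$. Then the reduced norm induces an exact sequence
$$
0\lra K_2(\cM)\lra K_2(\cO)\overset{\sgn_A}\lra(\Z/2)^{S(A)}\lra0.
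$$
\end{corollary}

\begin{proof}
For a nonzero prime $\mathfrak p$ of $\cO$, let $\mathfrak P$ be the prime of $\cM$ above it and let $\partial_{\mathfrak P}\colon K_2(A)\ra K_1(\cM/\mathfrak P)$ be the boundary map. Since $K_2$ of a finite field is zero, $K_2(\cM)$ is the common kernel of the maps $\partial_{\mathfrak P}$. Similarly, $K_2(\cO)$ is the common kernel of the tame symbols $\partial_{\mathfrak p}$. We claim that $\partial_{\mathfrak P}$ and $\partial_{\mathfrak p}\circ\Nrd$ have the same kernel.

Let $L$ be a finite unramified extension of $k_{\mathfrak p}$ which splits $A$, and let $\kappa$ be its residue field. Then $H=\cM\otimes_{\cO}\cO_L$ is a hereditary order in a matrix algebra over $L$, with semisimple quotient $(\cM/\mathfrak P)\otimes_{\cO/\mathfrak p}\kappa$. If $\varepsilon\in H$ is a primitive idempotent, then $\varepsilon H\varepsilon=\cO_L$ \cite{Re}, \S39. The exact functor $V\mapsto\varepsilon(V\otimes_{\cO}\cO_L)$ maps the localization sequence of $\cM$ to that of $\cO_L$. On $K_2(A)$ it induces $x\mapsto\Nrd(x)_L$. On $K_1(\cM/\mathfrak P)$ it induces the injection given by an embedding of the center of $\cM/\mathfrak P$ into $\kappa$. Since $L/k_{\mathfrak p}$ is unramified, the claim follows.

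By Theorem \ref{main1}, it remains to check that $\sgn_A$ is surjective on $K_2(\cO)$. This follows from Moore's reciprocity sequence \cite{Mi}, \S16: any family of signs at the real places can be compensated by $\pm1\in\mu(k_v)$ at a dyadic place $v$, and this does not affect the tame symbols.
\end{proof}

For a division algebra $D$, let $SL_n(D)$ be the group of $n\times n$ matrices over $D$ of reduced norm $1$.

\begin{corollary}
Let $D$ be a finite-dimensional central division algebra over $k$ and let $n\geq5$. Then the Schur multiplier $H_2(SL_n(D),\Z)$ is isomorphic to the kernel of $\sgn_D\colon K_2(k)\ra(\Z/2)^{S(D)}$.
\end{corollary}

\begin{proof}
By \cite{Wa}, $SL_n(D)$ is generated by elementary matrices. Its universal central extension is therefore the Steinberg group $\mathrm{St}_n(D)$, and the kernel of this extension is $K_2(D)$. See \cite{Mi}, \S5, and \cite{vdK}. Now apply Theorem \ref{main1}.
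\end{proof}

Our last application concerns rational group algebras.

\begin{corollary}
Let $G$ be a finite group, let $Z$ be the center of $\Q[G]$ and let $s$ be the number of irreducible complex characters of $G$ with Frobenius--Schur indicator $-1$. Then the reduced norm identifies $K_2(\Q[G])$ with a subgroup of index $2^s$ in $K_2(Z)$. If $s=0$, then $K_n(\Q[G])\simeq K_n(Z)$ for every $n\geq1$.
\end{corollary}

\begin{proof}
The characters with indicator $-1$ correspond to the pairs $(A,v)$, where $A$ is a simple factor of $\Q[G]$ and $v\in S(A)$. The assertions thus follow from Theorems \ref{main1} and \ref{main2}, applied to each simple factor.
\end{proof}

\end{document}
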